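\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Area-Minimizing Hypersurfaces]
{Regularity at Infinity for Area-Minimizing Hypersurfaces\\ in Complex Hyperbolic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an area-minimizing boundary in a complex, quaternionic, or octonionic hyperbolic space, asymptotic to a $C^2$ hypersurface, has no singular points near infinity and is a Lipschitz graph up to the sphere at infinity. No condition is imposed on the characteristic set. The same holds for the Bergman and Cheng--Yau metrics of strictly pseudoconvex domains. For smooth data in complex dimension $n$, the graph is $C^{n,1/2}$ away from the characteristic points. This exponent is sharp, and the graph is in general not $C^1$ at characteristic points.
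\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

The asymptotic Plateau problem asks for a complete area-minimizing hypersurface with a given boundary at infinity. Anderson \cite{An} solved it in the real hyperbolic space. Hardt and Lin \cite{HL} proved that the solutions have no singular points near a $C^{1,\alpha}$ asymptotic boundary and are $C^{1,\alpha}$ up to it. The higher regularity was determined by Lin \cite{Lin}, Tonegawa \cite{To}, and Han and Jiang \cite{HJ}. See Graham and Witten \cite{GW} for formal expansions, and Jiang and Xie \cite{JX} for recent work in higher codimension.

For the other hyperbolic spaces, existence was established by Lang \cite{La} and by Bangert and Lang \cite{BL}. Casteras and Ripoll \cite{CR} constructed solutions which are Killing graphs, for boundaries of a corresponding special form. Bernstein and Bhattacharya \cite{BB} studied the asymptotic regularity of minimal submanifolds of the complex hyperbolic space whose boundaries are tangent to the contact distribution. That class contains no hypersurfaces. To our knowledge, the counterpart of the theorem of Hardt and Lin has remained open, even in the complex hyperbolic plane. We prove it here for boundaries of sets with $C^2$ data at infinity.

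The difficulty lies in the anisotropy of the sphere at infinity. In the real case, every blow-up of the boundary is a hyperplane, and the convex hull property identifies the corresponding minimizer. In the other cases, the boundary may be tangent to the horizontal distribution, and the blow-ups near such points are quadrics. The main step of this paper is a Liouville theorem, which says that each of these quadrics bounds only one minimizer in a natural class and that this minimizer is smooth.

We now describe the metrics. Let $\bar\Omega$ be a smooth compact manifold with boundary and $\Omega$ be its interior. Fix a collar $\partial\Omega\times[0,\rho_0)$ with coordinates $(z,\rho)$, and set $t=\sqrt\rho$. Let $H\subset T\partial\Omega$ be a smooth distribution of even rank $p\ge2$ and corank $q\ge1$. Set
$$Q=p+2q=2m.$$
For a local frame $X_1,\cdots,X_p,Z_1,\cdots,Z_q$ of $T\partial\Omega$ with $X_i\in H$, we write
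$$(\mathring e_A)=(t\partial_t,\ tX_i,\ t^2Z_\alpha),\qquad \mathring e_0=t\partial_t.$$
A function $f$, smooth for $t>0$, belongs to $\cC^\mu$ if $(t\partial_t)^j\partial_z^\gamma f=O(t^\mu)$ as $t\to0$, locally uniformly in $z$, for all $j$ and $\gamma$.

\begin{definition}\label{def-adm}
A metric $g$ on $\Omega$ is {\it admissible} if $g=g_0+g_1$, where $\rho^2g_0$ is smooth on $\bar\Omega$, and each boundary point has a frame as above with
$$\lim_{t\to0}g_0(\mathring e_A,\mathring e_B)=\delta_{AB},\qquad g_1(\mathring e_A,\mathring e_B)\in\cC^{Q+1}.$$
\end{definition}

Such frames go back to \cite{EMM,Bi}. For $n\ge2$, the ball models of $\mathbb CH^n$, $\mathbb HH^n$, and $\mathbb OH^2$ are admissible, with $g_1=0$ and with $m=n$, $2n+1$, and $11$, respectively. Up to constant factors, the Bergman and Cheng--Yau metrics of a smoothly bounded strictly pseudoconvex domain in $\mathbb C^n$ are admissible, with $m=n$.

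A set $E\subset\Omega$ of locally finite perimeter is {\it minimizing} if no compactly supported change decreases its perimeter. We take $E$ to be open, with $M=\partial E\cap\Omega$ equal to the support of its perimeter measure. Let $\phi\in C^2(\partial\Omega)$ have $0$ as a regular value, and set
$$D=\{\phi<0\},\qquad\Sigma=\{\phi=0\}.$$
We say that $E$ is {\it asymptotic to} $D$ if it coincides with $\Omega$ near each point of $D$ and is empty near each point of $\{\phi>0\}$. Write $\nabla_H\phi=(X_1\phi,\cdots,X_p\phi)$. A point of $\Sigma$ is {\it characteristic} if $\nabla_H\phi$ vanishes there. Such points always exist if $\Sigma$ is a $2$-sphere in $S^3$, since otherwise $H\cap T\Sigma$ would be a line field on $\Sigma$.

Sections \ref{sec-nonchar} and \ref{sec-char} state the results, of which Theorem \ref{thm-main} is the principal one. Section \ref{sec-height} gives a height estimate and describes the blow-up limits. Section \ref{sec-exp} treats noncharacteristic points, and Section \ref{sec-liouville} proves the Liouville theorem. These are combined in Section \ref{sec-global}. Two appendices collect facts about minimizing sets and check that the metrics listed above are admissible.

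\section{Noncharacteristic Points}\label{sec-nonchar}

We begin with the model spaces and an explicit solution.

\begin{example}\label{exa-model}
Let $c=(c^\alpha_{ij})$ be a skew-symmetric bilinear map from $\R^p\times\R^p$ to $\R^q$. Let $N=\R^p\times\R^q$ be the group with the product
$$(x,y)(x',y')=\big(x+x',\ y+y'+\tfrac12c(x,x')\big).$$
The fields $X_i=\partial_{x_i}+\frac12c^\alpha_{ji}x_j\partial_{y_\alpha}$ and $Z_\alpha=\partial_{y_\alpha}$ are left invariant. The {\it model space} is $N\times(0,\infty)$, with the metric for which $(\mathring e_A)$ is orthonormal. Left translations and the dilations $(x,y,t)\mapsto(sx,s^2y,st)$ are isometries, and the volume element is $t^{-Q-1}dx\,dy\,dt$. If $N$ is the Heisenberg group, suitably normalized, this is $\mathbb CH^n$. In that case, the Cayley transform makes $(x,y,t^2)$ a smooth chart of the closed ball with one boundary point removed.

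For $t<1$, define $u(t)$ by $u(0)=0$ and $u'=t^Q(1-t^{2Q})^{-1/2}$. The level sets of $x_1-u(t)$ have the unit normal $(1-t^{2Q})^{1/2}\mathring e_1-t^Q\mathring e_0$, which is divergence free. Hence, they are minimizing in $\{t<1\}$. Their boundaries are hyperplanes, but
$$u=\frac{\rho^{m+1/2}}{Q+1}+O(\rho^{3m+1/2}).$$
\end{example}

The next result shows that the first singular term always has this order.

\begin{theorem}\label{thm-nonchar}
Let $g$ be admissible and $E$ be a minimizing set asymptotic to $D$. Suppose that $z_0\in\Sigma$ is noncharacteristic and that $\phi$ is smooth near $z_0$. Let $(r,z')$, with $z'\in\Sigma$, be the coordinates given by the flow of $\sum_i(X_i\phi)X_i/|\nabla_H\phi|$. Then, near $z_0$, $M$ is a graph $r=u(z',\rho)$, with
\begin{equation}\label{eq-expansion}
u=\sum_{j=1}^mu_j(z')\rho^j+u_*(z')\rho^{m+1/2}+R,\qquad R\in\cC^{Q+3/2},
\end{equation}
where all coefficients are smooth and $u_1,\cdots,u_m$ are determined locally by $\Sigma$ and $g$. In particular, $u\in C^{m,1/2}$ up to $\rho=0$. If $g_1=0$, then
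$$u=v_0+\rho^{m+1/2}v_1,$$
for some functions $v_0$ and $v_1$ which are smooth in $(z',\rho)$ up to $\rho=0$.
\end{theorem}

The theorem and its proof are local, so they also apply in the model spaces. For $g_1=0$, there are no logarithmic terms in any dimension, in contrast with the real case \cite{To,HJ}. The exponent cannot be improved for complete hypersurfaces.

\begin{theorem}\label{thm-sharp}
For each $n\ge2$, there is a smooth domain $D\subset\partial\mathbb CH^n$ with a noncharacteristic boundary point at which $u_*\neq0$, for every minimizing set asymptotic to $D$. Near this point, $u\notin C^{n,\alpha}$ for any $\alpha>1/2$.
\end{theorem}

\section{Characteristic Points}\label{sec-char}

At a characteristic point, even the first term of \eqref{eq-expansion} may fail to exist.

\begin{example}\label{exa-quadric}
In a model space, consider
$$P=\tfrac12Sx\cdot x+\ell\cdot y,$$
where $S$ is a symmetric matrix and $\ell\ne0$. Then $\nabla_HP=Tx$, for a matrix $T$ with symmetric part $S$. Assume that $T$ is invertible. We ask whether $\{P=\lambda\rho\}$ is minimal for some constant $\lambda$. In the frame $(\mathring e_A)$, its unit normal $\nu$ is proportional to $(-2\lambda t,Tx,t\ell)$. By Lemma \ref{lem-L} below, its mean curvature is a nonzero multiple of
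$$\tr S-S\nu_H\cdot\nu_H+2\lambda\big(Q-|\nu_H|^2\big),$$
where $\nu_H=(\nu_1,\cdots,\nu_p)$. As $x$ varies, $\nu_H$ fills the open unit ball. Hence, minimality requires $S=-2\lambda I$ and $\tr S=-2\lambda Q$. Since $p<Q$, this forces $S=0$ and $\lambda=0$.
\end{example}

Nevertheless, minimizers are regular near the whole asymptotic boundary. Fix a smooth vector field $Y$ on $\partial\Omega$ with $Y\phi>0$ on $\Sigma$. Its flow gives $C^2$ coordinates $(r,z')$, with $z'\in\Sigma$, in a neighborhood of $\Sigma$.

\begin{theorem}\label{thm-main}
Let $g$ be admissible, $\phi\in C^2(\partial\Omega)$, and $E$ be a minimizing set asymptotic to $D$. Then, for some $\delta>0$, the set $M\cap\{\rho<\delta\}$ is a smooth hypersurface with bounded second fundamental form with respect to $g$. It is a graph $r=u(z',\rho)$ over $\Sigma\times(0,\delta)$, and
$$|u|\le C\rho,\qquad|\partial_\rho u|\le C,\qquad\lim_{\rho\to0}\sup_\Sigma|D_{z'}u|=0.$$
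In particular, the singular set of $M$ is compact, and $M\cup\Sigma$ is a Lipschitz hypersurface with boundary near $\Sigma$.
\end{theorem}

As a consequence, $M$ has finite topological type if $\dim\Omega\le7$, for instance in $\mathbb CH^2$ and $\mathbb CH^3$. It has finitely many singular points if $\dim\Omega=8$.

At a characteristic point $z_0$, the matrix $(X_iX_j\phi(z_0))$ defines a bilinear form on $H$. We denote its symmetric part by $S$, and call $z_0$ {\it nondegenerate} if the full matrix is invertible.

\begin{theorem}\label{thm-char}
In the setting of Theorem \ref{thm-main}, let $z_0$ be a characteristic point.

$\mathrm{(i)}$ The blow-ups of $M$ at $z_0$ converge smoothly to a dilation invariant entire minimal graph in the model space at $z_0$. The limit does not depend on $E$.

$\mathrm{(ii)}$ If $S=0$, then $Du\to0$ at $(z_0,0)$.

$\mathrm{(iii)}$ If $z_0$ is nondegenerate and $S\ne0$, then $\partial_\rho u$ has no limit at $(z_0,0)$. Hence, $M\cup\Sigma$ is not $C^1$ near $z_0$.
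\end{theorem}

Part (iii) applies to round spheres in $\partial\mathbb CH^n$. Take $\phi=\operatorname{Re}z_1-s$, with $0<|s|<1$. The characteristic points are those with $z_2=\cdots=z_n=0$. A horizontal curve $\gamma$ of unit speed satisfies $\gamma''\cdot\bar\gamma=-1$, so $S=-sI$ at these points. They are nondegenerate since $S$ is definite. Thus, Lipschitz cannot be replaced by $C^1$ in Theorem \ref{thm-main}, even for analytic data.

\section{Height Estimates and Blow-up Limits}\label{sec-height}

We first introduce a linear operator which is used in all barrier arguments. Each function $g_0(\mathring e_A,\mathring e_B)$ is a smooth function of $(z,t)$ divided by a power of $t$. Since it has a limit, it is smooth up to $t=0$. Applying the inverse square root of the Gram matrix of $g$, we get an orthonormal frame with
\begin{equation}\label{eq-frame}
e_A=\mathring e_A+t\,h_{AB}\mathring e_B,\qquad\dv e_A=-Q\delta_{A0}+t\,h_A.
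\end{equation}
Here, $h_{AB}$ and $h_A$ are sums of smooth functions of $(z,t)$ and elements of $\cC^Q$. For a unit vector $\nu=\nu_Ae_A$, set
$$\cL_\nu\psi=(\delta_{AB}-\nu_A\nu_B)e_Ae_B\psi+(\dv e_A)e_A\psi-e_0\psi+\nu_0\nu_Ae_A\psi.$$

\begin{lemma}\label{lem-L}
$\mathrm{(i)}$ If $\nu=\nabla\psi/|\nabla\psi|$, then $\cL_\nu\psi=|\nabla\psi|\dv\nu$.

$\mathrm{(ii)}$ On a smooth minimal hypersurface $M$ with unit normal $\nu$,
$$\cL_\nu\psi=\Delta_M\psi-\langle e_0+\nu_A\nu_B\nabla_{e_A}e_B,\nabla^M\psi\rangle.$$

$\mathrm{(iii)}$ For any $\chi\in C^2(\partial\Omega)$,
\begin{align}
\cL_\nu t^2&=-2t^2\big(Q-1+\nu_0^2+O(t)\big),\label{eq-Lt}\\
\cL_\nu\chi&=t^2\big((\delta_{ij}-\nu_i\nu_j)X_iX_j\chi-\nu_0\nu_\alpha Z_\alpha\chi+\beta_iX_i\chi+O(t)|\chi|_{C^2}\big),\label{eq-Lchi}
\end{align}
where $\beta_i=\beta_i(z,\nu)$ is smooth. In a model space, $\beta_i=0$, and the error terms vanish if $\chi$ is the sum of a quadratic polynomial in $x$ and a linear function of $y$.
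\end{lemma}

\begin{proof}
The vector $W=\nu_A\nu_B\nabla_{e_A}e_B$ is orthogonal to $\nu$, because the frame is orthonormal. Hence,
$$\cL_\nu\psi=\Delta\psi-\nabla^2\psi(\nu,\nu)-\langle e_0+W,\nabla\psi-(\nu\psi)\nu\rangle.$$
This gives (i) and (ii). Formula \eqref{eq-Lt} follows from $e_At=t(\delta_{A0}+th_{A0})$ and \eqref{eq-frame}.

For \eqref{eq-Lchi}, we set $X_B=0$ or $Z_B=0$ if the index $B$ is not of the corresponding type. Then
$$e_B\chi=tX_B\chi+t^2\kappa_B,\qquad\kappa_B=Z_B\chi+h_{Bi}X_i\chi+th_{B\alpha}Z_\alpha\chi,$$
and
$$e_Ae_B\chi=\delta_{A0}(tX_B\chi+2t^2\kappa_B)+t^2(X_AX_B\chi+h_{A0}X_B\chi)+O(t^3)|\chi|_{C^2}.$$
The only terms of order $t$ in $\cL_\nu\chi$ are $-t\nu_0\nu_iX_i\chi$ and $t\nu_0\nu_iX_i\chi$, and they cancel. The terms of order $t^2$ give \eqref{eq-Lchi}. In a model space, all the $h$'s vanish, and so do $X_iZ_\alpha\chi$, $Z_\alpha X_i\chi$, and $Z_\alpha Z_\beta\chi$ for the stated $\chi$.
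\end{proof}

The following estimate takes the place of the convex hull property. It holds uniformly across the characteristic set.

\begin{lemma}\label{lem-height}
Let $G'\Subset G$ be open subsets of $\partial\Omega$. Suppose that $E$ is minimizing in $G\times(0,t_1)$ and asymptotic to $\{\phi<0\}$ over $G$. Then, in $G'\times(0,t_0)$,
\begin{equation}\label{eq-height}
\{\phi<-C_0t^2\}\subset E\subset\{\phi<C_0t^2\},
\end{equation}
where $t_0$ and $C_0$ depend only on $g$, $G$, $G'$, $t_1$, and $|\phi|_{C^2}$.
\end{lemma}

\begin{proof}
Take $G'\Subset G''\Subset G$ and a smooth $\chi\ge0$ with $\chi=0$ on $G'$ and $\chi>|\phi|$ on $\partial G''$. Set $\psi=\pm\phi-\chi-C_0t^2$. By Lemma \ref{lem-L}(iii), we can choose $t_0$ small and then $C_0$ large such that $\psi<0$ at $t=t_0$ and
\begin{equation}\label{eq-barrier}
\cL_\nu\psi>0\quad\text{for }t\le t_0\text{ and all }\nu.
\end{equation}
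Note that $\phi\to0$ along $M$ as $t\to0$. Hence, if $\psi$ is positive somewhere on $M\cap(G''\times(0,t_0))$, it attains its maximum on this set. Since $\partial_t\psi\ne0$, the maximum point is a regular point of $M$ by (F4) in Appendix A. This contradicts \eqref{eq-barrier} and Lemma \ref{lem-L}(ii).

Thus, $|\phi|\le C_0t^2$ on $M$ over $G'$. A point with $|\phi|>C_0t^2$ is joined to $\partial\Omega$ by a vertical segment disjoint from $M$, and \eqref{eq-height} follows.
\end{proof}

The same barrier gives existence for every admissible metric. Minimize the perimeter among sets equal to $D\times(0,1/k)$ in $\{t<1/k\}$. By \eqref{eq-barrier} with $\chi=0$, Lemma \ref{lem-L}(i), and (F5), the minimizers satisfy \eqref{eq-height}. Their limits as $k\to\infty$ are minimizing and asymptotic to $D$.

We now rescale, as Hardt and Lin \cite{HL} did in the real case. Take $z_k\to z_\infty$ and $t_k\to0$ with $|\phi(z_k)|\le C_0t_k^2$. Set
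$$\Theta_k(x,y,t)=\big(\exp(t_kx_iX_i+t_k^2y_\alpha Z_\alpha)z_k,\ t_kt\big),\qquad E_k=\Theta_k^{-1}E.$$
In exponential coordinates $s$, a frame $(Y_a)$ with $[Y_a,Y_b]=c_{ab}^dY_d$ has the form $Y_b=\partial_b+\frac12c^d_{ab}(0)s_a\partial_d+O(|s|^2)$. Hence, the pullbacks of $e_A$ and $g$ converge smoothly on compact sets to the frame and the metric of a model space. Its structure constants are given by $[X_i,X_j]=c_{ij}^\alpha Z_\alpha$ mod $H$ at $z_\infty$. By (F1), a subsequence of $E_k$ converges to a minimizing set $\hat E$.

Taylor's formula gives, locally uniformly,
\begin{align*}
t_k^{-2}\phi\circ\Theta_k&=t_k^{-2}\phi(z_k)+t_k^{-1}\nabla_H\phi(z_k)\cdot x\\
&\qquad+\tfrac12x_ix_jX_iX_j\phi(z_\infty)+y_\alpha Z_\alpha\phi(z_\infty)+o(1).
\end{align*}
Set $a_k=|\nabla_H\phi(z_k)|$. After passing to a subsequence, we are in one of two cases.

{\it Case 1: $a_k/t_k\to\infty$.} Let $\omega=\lim\nabla_H\phi(z_k)/a_k$. By \eqref{eq-height}, $\hat E=\{\omega\cdot x<0\}$. By (F2), $\partial E_k$ converges smoothly, with multiplicity one, to $\Pi=\{\omega\cdot x=0\}$.

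{\it Case 2: $a_k/t_k$ is bounded.} Then $z_\infty$ is characteristic, and $t_k^{-2}\phi\circ\Theta_k$ converges to
\begin{equation}\label{eq-P}
P=b_0+b\cdot x+\tfrac12Sx\cdot x+\ell\cdot y,\qquad\ell\neq0,
\end{equation}
with $\ell_\alpha=Z_\alpha\phi(z_\infty)$. Moreover,
\begin{equation}\label{eq-slab}
\{P<-C_0t^2\}\subset\hat E\subset\{P<C_0t^2\}.
\end{equation}

This discussion also applies if $E$ and $\phi$ depend on $k$, provided that the functions $\phi$ converge in $C^2$ to a function with $0$ as a regular value.

\section{Expansions at Noncharacteristic Points}\label{sec-exp}

This section contains the proofs of Theorems \ref{thm-nonchar} and \ref{thm-sharp}. We obtain tangential estimates by commuting derivatives with the equation, in the manner of Lee and Melrose \cite{LM}. We then regard the equation as an ODE in $t$ and iterate its integral formula, as in Han and Jiang \cite{HJ} and Han and Xie \cite[Sections 4 and 5]{HX}. The parity argument is that of \cite{GW}.

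We may rotate the $X_i$ and add horizontal fields to the $Z_\alpha$ without affecting Definition \ref{def-adm}. Thus, we assume that $X_1=\partial_r$ and that the other fields restrict to fields $X_i'$ and $Z_\alpha'$ tangent to $\Sigma$. On $\Sigma\times(0,t_0)$, set $V_0=t\partial_t$, and let $V_a$, $a\ge1$, be the fields $tX_i'$ and $t^2Z_\alpha'$.

The brackets of the $V$'s are combinations of the $V$'s with coefficients smooth up to $t=0$. Hence, the interior Schauder estimates hold uniformly for the metric in which they are orthonormal. We write $f\in\cB^\mu$ if $f$ and all its $V$-derivatives are $O(t^\mu)$, locally uniformly in $z'$. Set
$$L_0=I(V_0)+\sum_{a\ge1}V_a^2,\qquad I(\mu)=(\mu+1)(\mu-Q).$$

\begin{lemma}\label{lem-decay}
Let $L-L_0$ be an operator of order at most two in the $V$'s, with coefficients in $\cB^1$. Suppose $-1<\mu<\mu'<Q$. If $f\in\cB^\mu$ and $Lf\in\cB^{\mu'}$, then $f\in\cB^{\mu'}$.
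\end{lemma}

\begin{proof}
By iteration, we may assume $\mu'\le\mu+1$. For any smooth $\chi(z')$,
\begin{equation}\label{eq-indicial}
L(\chi t^\sigma)=I(\sigma)\chi t^\sigma+O(t^{\sigma+1}).
\end{equation}
Take balls $G'\Subset G$ in $\Sigma$, a function $\chi\ge0$ which vanishes on $G'$ and is positive on $\partial G$, and $\sigma\in(-1,\mu)$. For $\epsilon>0$, set
$$\psi=K_1\chi t^\mu+K_2t^{\mu'}+\epsilon t^\sigma.$$
Note that $I<0$ on $(-1,Q)$. We choose $t_0$ small, $K_1$ large, and then $K_2$ large, all independent of $\epsilon$. Then $L\psi\le-|Lf|$ in $G\times(0,t_0)$, and $\psi\ge|f|$ over $\partial G$, at $t=t_0$, and near $t=0$. Since $Lt^\sigma<0$, the maximum principle holds for $L$, and so $|f|\le\psi$. Let $\epsilon\to0$ and apply the Schauder estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-nonchar}]
There are four steps.

{\it Step 1. The graph and its equation.} Set $\eta=r/t$. In the coordinates $(\eta,z',t)$,
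$$\mathring e_0=V_0-\eta\partial_\eta,\qquad\mathring e_1=\partial_\eta.$$
Each remaining $\mathring e_A$ has the form $V_a+\eta t^2W_a$, where $W_a$ is a smooth vector field tangent to the level sets of $t$. Note that $t^2W_a$ is a smooth combination of $t\partial_\eta$ and the $V_b$, $b\ge1$. Hence, the frames $(\mathring e_A)$ and $(\partial_\eta,V_a)$ are related by a matrix which is smooth in $(\eta,z',t)$ up to $t=0$, and they agree at $\eta=0$.

All blow-ups centered near $z_0$ are in Case 1. By Lemma \ref{lem-height}, $\eta=O(t)$ on $M$. The smooth convergence in Case 1 then shows that, for small $t$, $M$ is a graph $\eta=w(z',t)$, where $w=O(t)$ and all $V$-derivatives of $w$ tend to zero as $t\to0$.

With respect to a smooth positive multiple of $t^{-Q}dz'dt$, the area integrand at $t=0$ is
$$1+\tfrac12(w+V_0w)^2+\tfrac12\sum_{a\ge1}(V_aw)^2+O\big(|w|^3+|Vw|^3\big).$$
The adjoints of $V_0$ and of $V_a$, $a\ge1$, are $Q-1-V_0$ and $-V_a$, up to terms of order $t$. Thus, the quadratic part has the Euler--Lagrange operator $-L_0$. Write $\mathbf w=(w,V_aw,V_aV_bw)_{a,b\ge0}$. With a suitable sign, the mean curvature of the graph is
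$$\cM(w)=F_0(z',t,\mathbf w)+F_1(z',t,\mathbf w).$$
Here, $F_0$ is the mean curvature for $g_0$. It is smooth up to $t=0$, and
\begin{equation}\label{eq-F0}
F_0(z',0,\mathbf w)=L_0w+O(|\mathbf w|^2).
\end{equation}
The function $F_1$ and its $\mathbf w$-derivatives are in $\cC^{Q+1}$, uniformly for small $\mathbf w$.

{\it Step 2. The formal solution.} Suppose that $\hat w$ is an odd polynomial in $t$ with smooth coefficients. Then $\psi=r-t\hat w$ is smooth in $(z,\rho)$. For the metric $g_0$, the function $|\nabla\psi|/t$ is positive and smooth in $(z,\rho)$, and $\Delta\psi-\langle\nabla\psi,\nabla\log|\nabla\psi|\rangle$ is a smooth function of $(z,\rho)$ divided by a power of $\rho$. Hence, the Taylor series of $F_0(z',t,\hat{\mathbf w})$ contains only odd powers of $t$.

By \eqref{eq-F0}, adding $\chi(z')t^j$ to $\hat w$ changes this series by $I(j)\chi t^j+O(t^{j+1})$. Since $Q$ is even, $I(j)\ne0$ for positive odd $j$. We can therefore choose $u_1,\cdots,u_m$ successively such that
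$$\hat w=\sum_{j=1}^mu_jt^{2j-1}\quad\text{satisfies}\quad\cM(\hat w)\in\cC^{Q+1}.$$

Set $v=w-\hat w$. Then
\begin{equation}\label{eq-L1}
L_1v=-\cM(\hat w),\qquad L_1=\int_0^1\cM'(\hat w+sv)\,ds.
\end{equation}
The coefficients of $L_1$ have bounded $V$-derivatives and tend to those of $L_0$. Since $v=O(t)$, the Schauder estimates give $v\in\cB^1$. Hence, $L_1$ and $L=\cM'(w)$ both satisfy the assumption of Lemma \ref{lem-decay}. It follows that $v\in\cB^\mu$ for $\mu=Q-1/2$.

{\it Step 3. Tangential derivatives.} We claim that $\partial^\gamma v\in\cB^\mu$ for every derivative $\partial^\gamma$ in $z'$. Assume this for $|\gamma|<k$. A coordinate field on $\Sigma$ is $t^{-2}$ times a smooth combination of the $V_a$. Hence, the derivatives of order $k$ are in $\cB^{\mu-2}$, where $\mu-2>-1$.

Take $|\gamma|=k$, and set $F=F_0+F_1$. Apply $\partial^\gamma$ to
$$F(z',t,\hat{\mathbf w}+\mathbf v)-F(z',t,\hat{\mathbf w})=-\cM(\hat w).$$
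Except for $F_{\mathbf w}(z',t,\mathbf w)\cdot\partial^\gamma\mathbf v$, every resulting term on the left contains a factor $\partial^{\gamma'}\mathbf v$ with $|\gamma'|<k$, by the mean value formula. Now, $\partial$ commutes with $V_0$, and $[\partial,V_a]$ is $t$ times a smooth tangential field. Thus, $\partial^\gamma V_av-V_a\partial^\gamma v$ and $\partial^\gamma V_aV_bv-V_aV_b\partial^\gamma v$ are sums of terms $t\chi\,\partial^{\gamma'}v$ and $t\chi V_c\partial^{\gamma'}v$, with $\chi$ smooth and $|\gamma'|\le k$. The same holds at lower orders. Consequently,
$$L\partial^\gamma v\in\cB^\mu+\sum_{|\gamma'|=k}\Big(\cB^1\,\partial^{\gamma'}v+\sum_c\cB^1\,V_c\partial^{\gamma'}v\Big).$$
By Lemma \ref{lem-decay}, all derivatives of order $k$ are in $\cB^{\mu-1}$. A second application shows that they are in $\cB^\mu$. This proves the claim, and so $v\in\cC^\mu$.

{\it Step 4. The normal direction.} We write \eqref{eq-L1} as
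$$I(V_0)v=f,\qquad f=-\cM(\hat w)-(L_1-L_0)v-\sum_{a\ge1}V_a^2v.$$
The coefficients of $L_1-L_0$ are now in $\cC^1$. Hence, $f\in\cC^{Q+1/2}$. Since $v$ is bounded, the solution $t^{-1}$ of the homogeneous equation does not occur, and
\begin{equation}\label{eq-ODE}
v=u_*(z')t^Q+\frac1{Q+1}\int_0^1\big(s^{-Q}-s\big)f(z',st)\,\frac{ds}s.
\end{equation}
The integral is in $\cC^{Q+1/2}$. Evaluating at a fixed $t>0$, we see that $u_*$ is smooth. With $u=tw$, we get \eqref{eq-expansion}. The remainder satisfies $\partial_\rho^j\partial^\gamma R=O(\rho^{m+3/4-j})$, so it is $C^{m,3/4}$.

Finally, let $g_1=0$, and let $C^\infty$ denote the functions smooth in $(z',t)$ up to $t=0$. If $v\in t^QC^\infty+\cC^\sigma$ for some $\sigma>Q$, then $f\in t^{Q+1}C^\infty+\cC^{\sigma+1}$ by \eqref{eq-F0}. Hence, $v\in t^QC^\infty+\cC^{\sigma+1}$ by \eqref{eq-ODE}. By induction, $u$ is smooth in $(z',t)$. Extend it smoothly to $t<0$. Its even part is a smooth function of $(z',\rho)$, and its odd part is $t^{Q+1}$ times such a function.
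\end{proof}

We will need a uniform version of two consequences of this proof. Suppose that $\phi$ ranges over a $C^\infty$-compact family with $\phi(z_0)=0$ and $\nabla_H\phi(z_0)\ne0$. Then
\begin{equation}\label{eq-uniform}
\Big|u-\sum_{j=1}^mu_jt^{2j}\Big|\le Ct^{Q},\qquad|D_{z'}u|\le Ct^2
\end{equation}
in a neighborhood of $z_0$, where $C$ and the neighborhood are independent of $\phi$ and $E$. Indeed, the blow-up argument in Step 1 allows $\phi$ and $E$ to vary, and the constants in Steps 2 and 3 depend only on the data and on the bounds from Step 1.

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
We use the coordinates of Example \ref{exa-model}. Take a bounded smooth domain $D\subset\{x_1<0\}$ in $N$ which agrees with $\{x_1<0\}$ near the origin. Then $M\cup\Sigma$ is compact in $N\times[0,\infty)$.

We claim that $x_1<0$ on $M$. Otherwise, $x_1$ attains a maximum $s\ge0$ on $M$. Each maximum point is regular by (F4), and $\cL_\nu x_1=0$ by Lemma \ref{lem-L}. By the strong maximum principle, $M$ contains an open and closed subset of the unbounded connected set $\{x_1=s\}$. This is impossible.

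Near the origin, we have $r=x_1$, $\hat w=0$, and $\cM(0)=0$. Thus, $-w$ is a positive solution of $L_1(-w)=0$. Take a small ball $G\subset\Sigma$ about the origin and a smooth $\chi$ with $\chi(0)=1$ and $\chi=-1$ on $\partial G$. Set $\psi=t^Q(\chi+\sqrt t)$. By \eqref{eq-indicial}, $L_1\psi>0$ and $L_11<0$ in $G\times(0,t_0)$, for some small $t_0$. For small $\epsilon>0$, we have $-w\ge\epsilon\psi$ on the boundary of this cylinder, and hence inside it. Therefore, $u_*(0)\le-\epsilon$.
\end{proof}

\section{Quadratic Boundary Data}\label{sec-liouville}

We now classify the limits in Case 2. The region between the two barriers in \eqref{eq-slab} has unbounded width, so we cannot start a sliding argument. Instead, we compare the largest and the smallest solutions by a flux argument of the kind used by Collin and Krust \cite{CK}. The estimate \eqref{eq-uniform} provides the decay which makes the flux at infinity vanish.

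\begin{theorem}\label{thm-liouville}
Let $P$ be as in \eqref{eq-P}, in a model space. Then there is at most one minimizing set $\hat E$ which satisfies \eqref{eq-slab} for some $C_0$. It has the form $\hat E=\{P<U(x,t)\}$, for a smooth function $U$ on $\R^p\times(0,\infty)$.
\end{theorem}

\begin{proof}
After rotating $y$ and multiplying $P$ by a positive constant, we assume $\ell\cdot y=y_1$. Assume that a solution exists, and take any large $C_0$. We prove that only one minimizing set satisfies \eqref{eq-slab} with this constant.

{\it Step 1. The extremal solutions.} Set $\psi=P-C_0t^2$ and $F=\{\psi<0\}$. By Lemma \ref{lem-L}, $\dv(\nabla\psi/|\nabla\psi|)>0$ in the whole model space. Exhaust the space by smooth relatively compact domains $\Omega_j$. Among the sets of least perimeter which agree with $F$ outside $\Omega_j$, let $F_j$ be one of largest volume. By (F5), $F_j\subset F$.

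Let $E'\subset F$ be any minimizing set. Then $E'\cap F_j$ is a compactly supported change of $E'$. In a relatively compact neighborhood of $\bar\Omega_j$, we have
$$\operatorname{Per}(E'\cup F_j)\le\operatorname{Per}(F_j)+\operatorname{Per}(E')-\operatorname{Per}(E'\cap F_j)\le\operatorname{Per}(F_j).$$
By the choice of $F_j$, we get $E'\subset F_j$. Hence, a subsequential limit $E^+$ of $F_j$ is the largest minimizing set contained in $F$. By taking complements, we also get the smallest minimizing set $E^-$ containing $\{P<-C_0t^2\}$. Every solution of \eqref{eq-slab} lies between $E^-$ and $E^+$. In particular, both $E^\pm$ satisfy \eqref{eq-slab}.

Translations in the negative $y_1$-direction map $F$ into itself, and hence map $E^+$ into itself. The same argument, applied to the complement, shows that they map $E^-$ into itself. By Lemma \ref{lem-graph}, $E^\pm=\{P<U^\pm\}$, with $U^\pm$ smooth and independent of $y_1$.

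Write $\nabla_HP=b+Tx$. If $x_0\in\ker T$, a left translation by $(x_0,y_0)$ preserves all $X_iP$ and $Z_\alpha P$, so it changes $P$ by a constant. Its composition with a suitable $y_1$-translation preserves $P$, and hence $E^\pm$. Therefore, $U^\pm$ depend only on $t$ and on the projection $\xi$ of $x$ onto $(\ker T)^\perp$. Set
$$W=U^+-U^-,\qquad a(\xi)=|b+T\xi|.$$
Then $0\le W\le2C_0t^2$ and $a(\xi)\ge c|\xi|-C$, for some $c>0$. It remains to prove $W=0$.

{\it Step 2. Decay of the difference.} We claim
\begin{equation}\label{eq-decayW}
a^{Q-2}W\le Ct^Q.
\end{equation}
Fix $x_0$ with $a=|b+Tx_0|>0$, and choose $y_0$ with $P(x_0,y_0)=0$. The dilation by $a$, followed by the left translation by $(x_0,y_0)$, pulls $a^{-2}P$ back to
$$P_\omega=\omega\cdot x+\tfrac12Sx\cdot x+y_1,\qquad|\omega|=1.$$
These functions form a compact family, and the origin is noncharacteristic for each of them. Hence, near the origin, the pulled back hypersurfaces are graphs $r=u^\pm$ which satisfy \eqref{eq-uniform} with the same $u_j$. In particular, $|u^+-u^-|\le Ct^Q$.

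At the origin, $dr=dP_\omega$. By the second estimate in \eqref{eq-uniform}, $\partial_{y_1}(r-u^+)\ge1/2$ in a fixed neighborhood of the origin. For fixed small $t$, the two hypersurfaces meet the $y_1$-axis at $y_1=a^{-2}U^\pm(x_0,at)=O(t^2)$. Therefore,
$$a^{-2}W(x_0,at)\le Ct^Q\quad\text{for }t\le\epsilon,$$
with $C$ and $\epsilon$ independent of $x_0$. This is \eqref{eq-decayW} in the region $t\le\epsilon a$. In the region $t\ge\epsilon a$, it follows from $W\le2C_0t^2$.

{\it Step 3. The flux.} Set $f^\pm=P-U^\pm$ and $\nu^\pm=\nabla f^\pm/|\nabla f^\pm|$. The level sets of $f^\pm$ are translates of $\partial E^\pm$, so $\dv\nu^\pm=0$. The frame components of $\nu^\pm$ depend only on $(\xi,t)$. Hence, for any smooth $\varphi(\xi,t)$ with compact support in $\{t>0\}$,
\begin{equation}\label{eq-weak}
\int\langle\nu^--\nu^+,\nabla\varphi\rangle\,d\sigma=0,\qquad d\sigma=t^{-Q-1}d\xi\,dt.
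\end{equation}
Since $W=f^--f^+$, we also have
$$J:=\langle\nu^--\nu^+,\nabla W\rangle=\tfrac12\big(|\nabla f^-|+|\nabla f^+|\big)|\nu^--\nu^+|^2\ge0.$$

Fix $\tau>0$. Take a smooth function $\theta$ with values in $[0,1]$ such that $\theta=0$ on $(-\infty,\tau]$ and $\theta'>0$ on $(\tau,\infty)$. Let $\zeta_R\ge0$ be a cutoff function which equals $1$ for $|(\xi,t)|\le R$ and $0$ for $|(\xi,t)|\ge2R$, with $|\nabla\zeta_R|\le Ct/R$. Since $W\le2C_0t^2$, we can take $\varphi=\zeta_R\theta(W)$ in \eqref{eq-weak}. This gives
$$\int\zeta_R\,\theta'(W)J\,d\sigma\le2\int_{\{W>\tau\}}|\nabla\zeta_R|\,d\sigma.$$
For large $R$, either $t\ge R/2$ or $a\ge cR/4$ on the support of $\nabla\zeta_R$. In both cases, $W\le Ct^QR^{2-Q}$. Hence, $W>\tau$ implies $t\ge c_\tau R^{1-2/Q}$ there. The right-hand side is thus at most
$$CR^{p-1}\int_{c_\tau R^{1-2/Q}}^\infty t^{-Q}\,dt=C_\tau R^{p-Q+2-2/Q}\le C_\tau R^{-2/Q},$$
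where we used $p\le Q-2$.

Letting $R\to\infty$, we get $\nu^+=\nu^-$ on $\{W>\tau\}$. Since $\partial_{y_1}f^\pm=1$, it follows that $\nabla W=0$ on this set. Therefore, $\theta(W)$ is constant. It vanishes for small $t$, so $W\le\tau$. Since $\tau$ is arbitrary, $W=0$.
\end{proof}

\section{Global Regularity}\label{sec-global}

We now combine the two types of blow-up limits.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take any sequence $(z_k,t_k)\in M$ with $t_k\to0$. By Lemma \ref{lem-height}, the blow-up procedure of Section \ref{sec-height} applies along a subsequence. The limit $\partial\hat E$ is smooth. This is clear in Case 1, and it follows from Theorem \ref{thm-liouville} in Case 2. By (F2), $\partial E_k$ converges smoothly. Since the sequence is arbitrary, $M$ is smooth near $\partial\Omega$ and has bounded second fundamental form there.

We claim that, along a further subsequence, there are a constant $\lambda$ and outward conormals $\vartheta_k$ of $E$ at $(z_k,t_k)$ such that
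\begin{equation}\label{eq-conormal}
\vartheta_k\to d\phi(z_\infty)-\lambda\,d\rho\quad\text{in }T^*\bar\Omega.
\end{equation}

{\it Case 1.} Let $\psi_k$ be the restriction of $t_k^{-2}\phi\circ\Theta_k$ to $\partial E_k$. Then $|\psi_k|\le C_0t^2$. The normals converge to $\omega_i\mathring e_i$. By \eqref{eq-Lchi}, $\cL_\nu\psi_k\to\kappa t^2$ locally uniformly, where
\begin{equation}\label{eq-kappa}
\kappa=(\delta_{ij}-\omega_i\omega_j)X_iX_j\phi(z_\infty)+\beta_i(z_\infty,\omega)X_i\phi(z_\infty).
\end{equation}
By Lemma \ref{lem-L}(ii) and the interior $W^{2,s}$ estimates with $s$ large, a subsequence of $\psi_k$ converges in $C^1_{\mathrm{loc}}$ to a function $\psi$ on $\Pi$ with $\cL_\nu\psi=\kappa t^2$. Set
$$\lambda=-\frac{\kappa}{2(Q-1)},\qquad h=\psi-\lambda t^2.$$
By \eqref{eq-Lt}, $\cL_\nu h=0$. Moreover, $h/t^2$ is bounded.

Suppose $K=\sup h/t^2>0$. Dilations and the left translations by $\{\omega\cdot x=0\}$ act transitively on $\Pi$ and preserve $\cL_\nu$. We move a maximizing sequence to a fixed point, rescale $h$ accordingly, and pass to a limit. This gives a solution $h_\infty\le Kt^2$, with equality at one point. But $\cL_\nu(h_\infty-Kt^2)=2K(Q-1)t^2>0$, which is a contradiction. The same argument applies to $-h$. Hence, $h=0$.

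Let $\tau_k$ be the part of $d(\phi-\lambda\rho)$ tangential to $M$ at $(z_k,t_k)$. We have shown that $|\tau_k|_g=o(t_k^2)$. The fields $X_i$, $Z_\alpha$, and $\partial_\rho$ have $g$-norms $O(t^{-2})$, so $\tau_k\to0$ in $T^*\bar\Omega$. Thus, the conormals $\vartheta_k=d(\phi-\lambda\rho)-\tau_k$ satisfy \eqref{eq-conormal}. They point outward because $\vartheta_k(\nu)=t_ka_k(1+o(1))$.

{\it Case 2.} There are outward conormals $\hat\vartheta_k$ of $E_k$ at $(0,0,1)$ which converge to $d(P-U)$. Define $\vartheta_k$ by $\Theta_k^*\vartheta_k=t_k^2\hat\vartheta_k$. At this point, $d\Theta_k$ maps $\partial_{x_i}$, $\partial_{y_\alpha}$, and $\partial_t$ to $t_kX_i$, $t_k^2Z_\alpha$, and $2t_k^2\partial_\rho$. Hence,
$$\vartheta_k(X_i)\to0,\qquad\vartheta_k(Z_\alpha)\to\ell_\alpha,\qquad\vartheta_k(\partial_\rho)\to-\tfrac12\partial_tU(0,1).$$
This is \eqref{eq-conormal}, with $\lambda=\partial_tU(0,1)/2$.

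By \eqref{eq-conormal}, for small $\rho$, the field $Y$ is transversal to $M$ and points out of $E$. By \eqref{eq-height}, each flow segment $|r|\le C\rho$ starts in $E$ and ends outside $\bar E$, and these segments cover $M$. Hence, each segment meets $M$ exactly once, and $M$ is a graph $r=u$ with $|u|\le C\rho$. Its conormal is $dr-du$. Thus, \eqref{eq-conormal} says
\begin{equation}\label{eq-Du}
D_{z'}u\to0,\qquad\partial_\rho u\to\frac{\lambda}{Y\phi(z_\infty)}.
\end{equation}
Every sequence tending to $\Sigma$ has a subsequence satisfying \eqref{eq-Du}. The stated estimates follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-char}]
(i) Take $z_k=z_0$. For any $t_k\to0$, we are in Case 2 with the same $P=\frac12Sx\cdot x+\ell\cdot y$. By Theorem \ref{thm-liouville}, the limit is a smooth graph independent of $E$ and of the sequence. It is dilation invariant because \eqref{eq-slab} is.

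(ii) Consider a sequence in $M$ tending to $z_0$. In Case 1, we have $\kappa=0$ by \eqref{eq-kappa}. In Case 2, $P=b_0+b\cdot x+\ell\cdot y$. The level sets of $P$ have $\nu_0=0$, so they are minimal by Lemma \ref{lem-L}. By (F5), $\{P<0\}$ is minimizing, and hence $U=0$ by Theorem \ref{thm-liouville}. In both cases, \eqref{eq-Du} holds with $\lambda=0$.

(iii) Suppose that $\partial_\rho u$ has a limit at $(z_0,0)$. Then $u/\rho$ has the same limit, and so $\phi/\rho$ tends to a constant $\lambda$ along $M$ at $z_0$. The graph in (i) must then be $\{P=\lambda t^2\}$. By Example \ref{exa-quadric}, this hypersurface is not minimal, which is a contradiction.
\end{proof}

\section{Appendix A: Minimizing Sets}

We use the following standard properties of minimizing sets in a smooth Riemannian manifold of dimension $d$; see \cite{Gi} and \cite[Chapters 5 and 7]{Si}.

(F1) If the metrics converge smoothly on compact sets, a sequence of minimizing sets has a subsequence converging in $L^1_{\mathrm{loc}}$ to a minimizing set. The perimeter measures converge, and the boundaries converge locally in the Hausdorff sense.

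(F2) Near a regular point of the limit, the boundaries are eventually smooth and converge smoothly with multiplicity one.

(F3) The singular set is closed and has Hausdorff dimension at most $d-8$. It is empty for $d\le7$ and discrete for $d=8$. Small balls of radius $s$ contain area at most $Cs^{d-1}$. Consequently, on a compact part of $M$, there are Lipschitz functions $0\le\zeta_j\le1$ which vanish near the singular set, with $\zeta_j\to1$ almost everywhere and $\int_M|\nabla^M\zeta_j|^2\to0$.

(F4) A point of $M$ is regular if, near this point, $M$ lies on one side of a $C^2$ hypersurface through it, or if $M$ is a Lipschitz graph near it.

(F5) Let $\psi\in C^2$ and $\nu=\nabla\psi/|\nabla\psi|$. Suppose that $\nabla\psi\ne0$ and $\dv\nu>0$ on $\{\psi\ge0\}$. If $E$ is any set of locally finite perimeter and $E\cap\{\psi>0\}$ is relatively compact with positive volume, then removing this part decreases the perimeter of $E$. If instead $\nabla\psi\neq0$ and $\dv\nu=0$ everywhere, then the sublevel sets of $\psi$ are minimizing. Both statements follow from the divergence theorem.

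The next lemma is a version of the classical regularity of nonparametric minimizers. We include a proof, which uses the cutoff function of Korevaar \cite{Ko}.

\begin{lemma}\label{lem-graph}
Let $G\subset\R^{d-1}$ be open, and let $G\times\R$, with coordinates $(\xi,y)$, carry a smooth metric invariant under translations in $y$. Let $E$ be a minimizing set which is mapped into itself by all negative translations. Suppose that, over each compact subset of $G$, we have $\{y<-C\}\subset E\subset\{y<C\}$ for some $C$. Then $M=\partial E$ is a smooth graph over $G$.
\end{lemma}

\begin{proof}
Fix $(\xi_0,y_0)\in M$, and work over a closed ball about $\xi_0$. Let $\nu$ be the outward normal on the regular part of $M$. The function $f=\langle\nu,\partial_y\rangle$ is nonnegative by the monotonicity of $E$. It satisfies the Jacobi equation, since $\partial_y$ is a Killing field. Hence, $\Delta_Mf\le\Lambda f$, where $\Lambda>0$ bounds the Ricci curvature.

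Set
$$\sigma=1+y-y_0-K|\xi-\xi_0|^2,\qquad\eta=e^{k\sigma}-1.$$
We take $K$ so large that the compact set $M\cap\{\sigma\ge0\}$ lies over the interior of the ball. Note that
$$1=\langle\partial_y,\nabla\sigma\rangle\le|\partial_y||\nabla^M\sigma|+f|\nabla\sigma|.$$
Thus, $|\nabla^M\sigma|\ge c>0$ where $f\le\epsilon_0$, for some small $\epsilon_0$. Since $M$ is minimal, $\Delta_M\sigma\ge-C$. For large $k$, we obtain
$$\Delta_M\eta\ge e^{k\sigma}(c^2k^2-Ck)\ge\Lambda\eta\quad\text{where }f\le\epsilon_0.$$

Choose $\epsilon>0$ with $\epsilon\eta\le\epsilon_0$ on $M$, and set $h=(\epsilon\eta-f)_+$. Then $h$ is bounded, vanishes where $\sigma\le0$, and satisfies $\Delta_Mh\ge\Lambda h$ where it is positive. Multiplying by $\zeta_j^2h$, with $\zeta_j$ from (F3), we get
$$\Lambda\int_M\zeta_j^2h^2\le\int_Mh^2|\nabla^M\zeta_j|^2\to0.$$
Hence, $f\ge\epsilon\eta$, and $f$ has a positive lower bound near $(\xi_0,y_0)$. Therefore, the characteristic function of $E$ is locally nonincreasing in all coordinate directions close to $\partial_y$. Thus, $M$ is a Lipschitz graph near this point, and it is smooth by (F4), with $f>0$. By monotonicity, each vertical line meets $M$ exactly once.
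\end{proof}

\section{Appendix B: Admissible Metrics}

In geodesic polar coordinates, the metric of $\mathbb CH^n$, $\mathbb HH^n$, or $\mathbb OH^2$ with curvature in $[-4,-1]$ is
$$ds^2+\sinh^2s\,g_H+\sinh^2s\cosh^2s\,g_V,$$
where $g_H+g_V$ is the splitting of the round metric given by the Hopf fibration. The radius in the ball model is $\tanh s$. With $\rho=1-\tanh^2s$, the metric becomes
$$\frac{d\rho^2}{4\rho^2(1-\rho)}+\frac{1-\rho}{\rho}\,g_H+\frac{1-\rho}{\rho^2}\,g_V.$$
It is admissible, with $(p,q)=(2n-2,1)$, $(4n-4,3)$, and $(8,7)$, respectively.

Next, let $\Omega=\{\rho>0\}\subset\mathbb C^n$ be smoothly bounded and strictly pseudoconvex. Let $J$ be the complex structure and $H$ be the complex tangent bundle of $\partial\Omega$. Define the collar by the flow of $\nabla\rho/|\nabla\rho|^2$, and set $\theta=d\rho\circ J$. The potential $-\log\rho$ gives
$$g_0=\frac{d\rho^2+\theta^2}{4\rho^2}-\frac{\rho_{j\bar k}\,dz^jd\bar z^k}{\rho}.$$
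Choose $X_i$ orthonormal for $-\rho_{j\bar k}\,dz^jd\bar z^k$ and $Z$ with $\theta(Z)=2$ on $\partial\Omega$. Since $\theta(\partial_\rho)=0$ and $\theta(X_i)=O(\rho)$, we have $g_0(\mathring e_A,\mathring e_B)\to\delta_{AB}$.

By the expansions of Fefferman \cite{Fe} and of Lee and Melrose \cite{LM}, constant multiples of the Bergman metric and of the Cheng--Yau metric \cite{CY} have potentials $-\log\rho+\psi$. Here, $\rho$ is a suitable smooth defining function, and $\psi=O(\rho^{n+1}|\log\rho|)$, together with all its derivatives under $t\partial_t$ and $\partial_z$. Hence, $\psi\in\cC^{2n+1}=\cC^{Q+1}$. The span of the $\mathring e_A$ over the smooth functions of $(z,t)$ is preserved by $J$ and by brackets. Therefore, the frame components of $\partial\bar\partial\psi$ are in $\cC^{Q+1}$, and both metrics are admissible.

\end{document}
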